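\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Finite volume without closed geodesics]
{Complete manifolds of finite volume without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we construct in every sufficiently large dimension a complete Riemannian manifold of finite volume that has no closed geodesic. This gives a negative answer to a question of Bangert.
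\end{abstract}
\maketitle

\section{Introduction}

Every closed Riemannian manifold carries a closed geodesic \cite{LF51}. This fails for complete non-compact manifolds, on which loops can slide off to infinity, and one looks for a hypothesis that could replace compactness. Finite volume is the natural candidate, since it makes almost every geodesic recurrent. For surfaces it is enough, by the work of Thorbergsson \cite{Tho78} and Bangert \cite{Ban80}: a complete surface of finite area even has infinitely many closed geodesics. Bangert asked whether every complete Riemannian manifold of finite volume has at least one \cite[Question~2.3.1]{BM21}. The question is recalled by Allais and Soethe \cite{AS20}, who developed Bangert's method on planes and cylinders, and it is recorded as open in all dimensions greater than two in \cite{Bea26}. The purpose of this article is to show that the answer is negative.

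Throughout, metrics are smooth, and a closed geodesic is a non-constant periodic geodesic, with no condition on its homotopy class or its self-intersections.

\begin{thm}\label{thm:main}
For every sufficiently large integer $n$, there exists a connected complete Riemannian manifold of dimension $n$ and finite volume that has no closed geodesic.
\end{thm}

Our manifold is a bundle of compact nilmanifolds over the product of a Euclidean space and two copies of a hyperbolic surface $N=\Gamma\backslash\Hyp$, where $\Gamma\subset\SL_2(\Z)$ has no parabolic element. It is aspherical and of infinite topological type. The dimension given by the proof is very large, and the question remains open in low dimensions, in particular in dimension three.

Let us describe the mechanism. Twist a $2$-torus over $N$ by the linear action of $\Gamma$. A non-zero momentum along this torus acts on $\Hyp$ as a potential whose level sets are horocycles, and a closed geodesic with such a momentum must close up in $\Hyp$. But a charged particle in a strong magnetic field drifts along the level sets of the potential, always in the same direction, so it never closes up. This persists when the torus is shrunk at infinity, slowly enough for the drift and fast enough for the volume.

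In a Riemannian manifold, the charge is a momentum $z$ along a circle. The main difficulty is that $z$ can be arbitrarily small, so that no fixed field is strong for all geodesics. This is why we use two copies of $N$. On the first one, we put a sequence of stronger and stronger fields, which makes the volume grow polynomially. Over the second one, we twist a Heisenberg nilmanifold of dimension $2m+1$ whose center is the circle. Shrinking its $2m$ horizontal directions compensates this growth if $m$ is large. The shrinking prevents some geodesics from reaching the fields that are strong for their charge. For these geodesics, however, the nilmanifold itself acts on the second copy as a field proportional to $1/z$, and they drift there instead.

Apart from classical facts, we only use the following case of the growth tightness theorem of Dal'Bo, Peign\'e, Picaud and Sambusetti (see also \cite{ACT15}). Their parabolic gap condition holds for lattices, whose critical exponent is $1$ while that of a parabolic subgroup is $1/2$.

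\begin{thm}[\cite{DPPS11}]\label{thm:tight}
Let $G$ be a torsion-free lattice of $\mathrm{PSL}_2(\R)$, let $\Gamma$ be a non-trivial normal subgroup of $G$ and let $o\in\Gamma\backslash\Hyp$. There exists $\sigma_0\in(0,1)$ such that $\sum_{g\in G/\Gamma}e^{-\sigma_0\dist(o,go)}<\infty$.
\end{thm}

We close this introduction with the related literature. In higher dimensions, closed geodesics on non-compact manifolds were obtained under assumptions on the loop space and on the geometry at infinity by Benci and Giannoni \cite{BG92} and by Asselle and Mazzucchelli \cite{AM17}. Rotman \cite{Rot13} showed that finite volume forces arbitrarily short geodesic loops. On manifolds with locally convex ends, Chambers, Liokumovich, Nabutovsky and Rotman \cite{CLNR} found stationary geodesic nets, Beach \cite{Bea26} bounded their length by the volume, and Dey \cite{Dey23} found closed geodesics under topological assumptions. Burns and Matveev \cite{BM21} suggested looking for a counter-example to Bangert's question among integrable flows with irrational frequencies; our construction is of a different kind. Its closest ancestor is the horocycle flow, seen by Ginzburg as a magnetic flow without periodic orbits \cite{Gin00}. We also borrow three classical ideas from physics: the Kaluza--Klein description of a charge as a momentum, virial identities, and the drift of the guiding center \cite{Nor63}. In indefinite signature, a compact manifold without closed geodesics was recently found by Allout and Chaib \cite{AC26}.

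\subsection*{Organization of the paper}
In Section~\ref{se:prelim}, we construct $N$ and study drifting curves. In Section~\ref{se:metric}, we define the metric and show that it is complete and of finite volume. We then exclude closed geodesics according to their conserved momenta. Section~\ref{se:vanishing} treats the case where one of them vanishes, Section~\ref{se:small} the case of a small charge, and Section~\ref{se:large} the remaining case.

\section{Preliminaries}\label{se:prelim}

\subsection{Hamiltonian conventions}
We describe a Riemannian metric on $M$ by its dual quadratic form $H:T^*M\to\R$. The geodesic flow is given on $\{H=1\}$ by $\dot F=\frac12\{F,H\}$, where $\{x,p_x\}=1$. A function $F$ on $M$ satisfies $|\dot F|\leq\sqrt{H(\ud F)}$. Differentials of functions on the cotangent bundle of a Riemannian manifold are measured in the Sasaki metric, so that $|\{F,G\}|\leq|\ud F||\ud G|$. We omit the differential in integrals over time, and $\oint$ is the integral over one period.

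\subsection{The hyperbolic plane}
Let $\Hyp=\{\tau=x+iy\mid y>0\}$, with area form $\ud(\ud x/y)$. If $\dist(\tau,\tau')=d$, then
\begin{equation}\label{eq:hyp}
|x'-x|\leq y\sinh d,\qquad e^{-d}\leq y'/y\leq e^d.
\end{equation}
For $f=(f^1,f^2)\in\R^2$, we set $|f|_\tau^2:=|f^1-\tau f^2|^2/y$. This quadratic form has determinant $1$, and $|gf|_{g\tau}=|f|_\tau$ for $g\in\SL_2(\R)$. Any $f\neq0$ can be moved by $\SL_2(\R)$ to $(1,0)$, for which $|f|^2_\tau=1/y$.

\subsection{The surface}

\begin{lem}\label{lem:surface}
There exists a subgroup $\Gamma\subset\SL_2(\Z)$ whose non-trivial elements are all hyperbolic, such that $N:=\Gamma\backslash\Hyp$ has the following properties.
\begin{enumerate}
\item There exist $\sigma\in(0,1)$ and a smooth function $\varphi$ on $N$ with bounded Hessian such that $|\ud\varphi|\leq\sigma$ and $\int_Ne^{-\varphi}<\infty$.
\item There exists a smooth map $q=(q^+,q^-):N\to\R^{n_0}\times\R^{n_0}$, bounded in $C^2$, such that $q^+\cdot\ud q^-$ is a primitive of the area form.
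\end{enumerate}
\end{lem}

\begin{proof}
The principal congruence subgroup $G$ of level $3$ acts freely on $\Hyp$, and $N_0:=G\backslash\Hyp$ is a sphere with four cusps. It has a free basis $g_1,g_2,g_3$ such that every parabolic element is conjugate to a power of $g_1$, $g_2$, $g_3$ or $g_1g_2g_3$. Map $G$ onto the free group $F_2$ by sending $g_1,g_2$ to the first generator and $g_3$ to the second. The kernel $\Gamma$ is non-trivial and has no parabolic element. Its non-trivial elements thus have $|\mathrm{trace}|\geq3$, and the injectivity radius of $N$ is bounded from below.

(1) Take $\sigma_0$ from Theorem~\ref{thm:tight}, and let $\mathcal D$ be the Dirichlet domain of $G$ centered at a lift $\tilde o$ of $o$. Then
\[
\int_Ne^{-\sigma_0\dist(o,\cdot)}\leq\sum_{g\in G/\Gamma}e^{-\sigma_0\dist(o,go)}\int_{\mathcal D}e^{\sigma_0\dist(\tilde o,\cdot)}<\infty,
\]
because $\int_1^\infty y^{\sigma_0-2}\ud y<\infty$. We fix $\sigma\in(\sigma_0,1)$ and obtain $\varphi$ by convolving $\sigma_0\dist(o,\cdot)$ with a smooth radial kernel of small support.

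(2) We first find a bounded primitive by the usual argument for non-amenable covers (compare \cite{BW92}). Write the area form of $N_0$ as $\ud\alpha_0+\Omega$, where $\alpha_0=\ud x/y$ far out in each cusp and $\Omega$ is supported in a small disk. The lift of $\Omega$ to $N$ is a sum of translates $\Omega_g$, $g\in F_2$. Orient the Cayley tree of $F_2$ towards one of its ends, so that each vertex has one parent and three children. If $h$ is a child of $g$, then $\Omega_g-\Omega_h=\ud\alpha_{g,h}$, where $\alpha_{g,h}$ is a translate of one of finitely many compactly supported forms. Since $\sum\ud\alpha_{g,h}=2\sum\Omega_g$, the form $\alpha:=\alpha_0+\frac12\sum\alpha_{g,h}$ is a primitive of the area form of $N$. It is bounded, as is each of its derivatives.

Cover $N$ by small balls of a fixed radius centered at a separated net. Color them with finitely many colors, so that the doubled balls of a given color are disjoint. Using a partition of unity and cut-off normal coordinates, write $\alpha$ as a sum over the balls of forms $h_1\ud h_2+h_3\ud h_4$, where the $h_i$ are supported in the doubled ball and uniformly bounded in $C^2$. Adding up the functions of a given color, we get the components of $q$.
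\end{proof}

\subsection{Drifting curves}
Let $\varphi$ be any smooth function on $\Hyp$ with $|\ud\varphi|\leq\sigma$. We set
\begin{equation}\label{eq:Xi}
\Phi:=\varphi-\log y,\qquad \Xi:=y^2(-\Phi_y\partial_x+\Phi_x\partial_y).
\end{equation}
Then $|\Xi|=|\ud\Phi|\leq2$, $\ud\Phi(\Xi)=0$ and $\ud x(\Xi)\geq(1-\sigma)y$. The next lemma describes the approximate orbits of $\Xi$.

\begin{lem}\label{lem:drift}
There exist $\gamma,\delta_0,C_0>0$, depending only on $\sigma$, with the following property. Let $I$ be a compact interval, and let $c:I\to\Hyp$ and $l:I\to\R$ be $C^1$ with $\dot l\geq0$. Write $l(J):=\int_J\dot l$, and assume that, for some $0<\delta\leq\delta_0$ and all intervals $J\subset I$,
\begin{equation}\label{eq:pseudo}
\int_J|\dot c-\dot l\,\Xi(c)|\leq\delta\,(l(J)+1).
\end{equation}
Let $x_-+iy_-$ and $x_++iy_+$ be the initial and final points of $c$.
\begin{enumerate}
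\item If $l(I)\leq1/\delta$, these points are at distance at most $C_0\log(1/\delta)$.
\item If $l(I)\geq1/\delta$, then $x_+-x_-\geq\delta^{-\gamma}(y_-+y_+)$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $l(I)\leq1$ is clear. By subdividing $I$ in (2), we may assume that $1\leq l(I)\leq2/\delta$. Then $\Phi$ varies by at most $6$ along $c$. Cut $I$ into $\nu$ pieces with $l\in[\frac12,1]$, and let $x_i+iy_i$, $0\leq i\leq\nu$, be the values of $c$ at the cuts. Each piece has length at most $3$, so that $C^{-1}y_i\leq x_{i+1}-x_i\leq Cy_i$ for small $\delta$. Set $h:=\max y_i/\min y_i$ and $\lambda:=(x_+-x_-)/\max y_i$. Then
\[
\nu/(Ch)\leq\lambda\leq C\nu.
\]
The highest and the lowest of our points are at distance at most $\log h+2\log(1+\lambda)$. Comparing their values of $\Phi$, we get $\log h\leq6+\sigma(\log h+2\log(1+\lambda))$, that is
\[
h\leq C(1+\lambda)^{2\sigma/(1-\sigma)}.
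\]
The endpoints are at distance at most $2\log h+2\log(1+\lambda)$, whence (1). We also get $(1+\lambda)^{(1+\sigma)/(1-\sigma)}\geq\nu/C$, whence (2) with $\gamma=(1-\sigma)/2$.
\end{proof}

\section{Construction of the metric}\label{se:metric}

We fix $N$, $\varphi$ and $q$ as in Lemma~\ref{lem:surface}, and set $\kappa:=1/40$, $k:=4n_0+4$ and $K_0:=4k+30$. The other parameters are chosen in the following order, each one in terms of the previous ones:
\begin{enumerate}
\item a large $K\geq2K_0$ and a small $\theta>0$;
\item a large $L$, and $\varepsilon:=1/(8L(100K)^2)$;
\item any sufficiently large integer $m$;
\item a large $R_0$, which determines $\rho_j:=R_{j-1}^K$ and $R_j:=\rho_j^{100}$ for $j\geq1$;
\item small numbers $\delta_j\in(0,1)$ for $j\geq2$, given by Lemma~\ref{lem:interface}.
\end{enumerate}
Unless otherwise stated, constants $C$ may depend on (1)--(3), but not on (4)--(5).

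\subsection{The manifold}
Let $\mathcal N$ be the left quotient by its integer points of the Heisenberg group $\R^m\times\R^m\times\R$, with law
\[
(a,a',h)(\bar a,\bar a',\bar h)=(a+\bar a,\ a'+\bar a',\ h+\bar h+a'\cdot\bar a-a\cdot\bar a').
\]
An element $g\in\SL_2(\Z)$ acts by its inverse transpose on $\mathbb T^2=\R^2/\Z^2$ and on each pair $(a_i,a_i')$, hence on $\mathcal N$. For $n_1\in\{1,2\}$, we set
\[
M:=\Gamma\backslash(\Hyp\times\mathbb T^2)\ \times\ \Gamma\backslash(\Hyp\times\mathbb T^2\times\mathcal N)\ \times\ \R^{2n_0}\times\R^{n_1}\times\R^5 .
\]
Its dimension $2m+2n_0+14+n_1$ takes every large value. We denote the points of the two copies of $\Hyp$ by $\tau_1,\tau_2$, and the Euclidean coordinates by
\[
Z=(Z^+,Z^-)\in\R^{2n_0},\qquad v\in\R^{n_1},\qquad (t,u,s_1,s_2,\zeta)\in\R^5.
\]
Let $\eta$ be the momentum conjugate to $(\tau_1,Z)$, let $\xi$ be the one conjugate to $\tau_2$, and let $f_1,f_2\in\R^2$ be the momenta along the two tori. The standard left-invariant vector fields of $\mathcal N$ define momenta $P,Q\in\R^m$ and $z\in\R$, whose only non-zero brackets are $\{P_i,Q_i\}=2z$. We call $z$ the \emph{charge}. The vectors $f_1$, $f_2$ and $(P_i,Q_i)$ transform under $\Gamma$ by the standard representation, so that
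\[
S:=\sum_{i=1}^m|(P_i,Q_i)|^2_{\tau_2},\qquad \Delta:=\sqrt{|P|^2|Q|^2-(P\cdot Q)^2}
\]
are functions on $T^*M$. If $\Delta>0$, then
\begin{equation}\label{eq:S}
S=2\Delta\cosh d,\qquad\text{where }d:=\dist(\tau_2,c_0),\quad c_0=x_0+iy_0:=\frac{P\cdot Q+i\Delta}{|Q|^2}.
\end{equation}
If $\Delta=0$ and $S\neq0$, then $\log S$ is a Busemann function of $\tau_2$.

\subsection{A sequence of magnetic fields}
On $N\times\R^{2n_0}$, we define for $j\geq1$
\begin{gather*}
Y_j:=q+R_j^{-2}Z,\qquad g_j:=g_N+|\ud Y_j|^2,\\
\vartheta_j:=R_j^2(Z^-\cdot\ud q^+-Z^+\cdot\ud q^-)-Z^+\cdot\ud Z^-.
\end{gather*}
By expanding $Y_j^+\cdot\ud Y_j^-$, one finds
\begin{equation}\label{eq:field}
\vartheta_j=R_j^4(q^+\cdot\ud q^--Y_j^+\cdot\ud Y_j^-)+R_j^2\,\ud(q^+\cdot Z^-).
\end{equation}
Thus, in the coordinates $(\tau_1,Y_j)$, both $g_j$ and $\ud\vartheta_j$ split, and the field on $N$ is $R_j^4$ times the area form. We set
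\begin{align*}
G_j&:=R_j^{-6}|\eta-z\vartheta_j|^2_{g_j}+R_j^{-1}z^2(1+|Y_j|^2)^k,\\
H_j&:=G_j+R_j^{-20}p_\zeta^2+\rho_j^{-1}z^2(1-\zeta/\rho_j)^{2k}.
\end{align*}
The slow oscillator $\zeta$ will keep a geodesic that enters a field from leaving it too soon. We compare these forms with
\[
G_*:=|\eta|^2+z^2(1+|Z|^{2k}),\qquad H_*:=G_*+p_\zeta^2+z^2\zeta^{2k}.
\]
Here and below, norms without subscript refer to the product metric in the coordinates $(\tau_1,Z,\zeta)$, and $z$ is treated as a parameter in differentials.

\begin{lem}\label{lem:Hj}
We have $R_j^{-K_0}G_*\leq G_j$ and $R_j^{-K_0}H_*\leq H_j\leq C\rho_j^{-1}H_*$. In particular, $2H_{j+1}\leq H_j\leq H_*$. Moreover, $|\ud G_j|\leq\rho_j^{-87}$ where $|z|\leq1$ and $|\eta|,|Z|\leq\rho_j^6$.
\end{lem}

\begin{proof}
We drop the index $j$. A covector $\lambda=\lambda_\tau+\lambda_Z\cdot\ud Z$ satisfies
\begin{equation}\label{eq:norm}
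|\lambda|_g^2=|\lambda_\tau-R^2\lambda_Z\cdot\ud q|^2+R^4|\lambda_Z|^2.
\end{equation}
So the first term of $G$ is $R^{-2}$ times a quadratic form in $(\eta,zZ)$ whose coefficients are bounded in $C^1$. This gives the upper bounds. Conversely, $|Z|\leq R^2(|Y|+C)$ gives $z^2(1+|Z|^{2k})\leq CR^{4k+1}G$ and $z^2|\vartheta|^2\leq CR^9G$, while \eqref{eq:norm} gives $|\eta-z\vartheta|^2\leq CR^6G$. Finally, $p_\zeta^2\leq R^{20}H_j$ and $z^2\zeta^{2k}\leq C\rho^{2k}RH_j$.
\end{proof}

Let $\chi(s):=(1+\exp(-s/(1-s^2)))^{-1}$ on $(-1,1)$, extended smoothly by $0$ and $1$. It satisfies $\chi(0)=\frac12$ and $\min(\chi,1-\chi)\leq2\chi'$. We set $w_1:=0$ and $\chi_1:=1$, and for $j\geq2$ we set $w_j:=R_{j-1}$ and $\chi_j(w):=\chi((w-w_j)/\delta_j)$. For $w>0$, the convex combination
\[
\cH_w:=\sum_{j\geq1}\big(\chi_j(w)-\chi_{j+1}(w)\big)H_j
\]
is equal to $H_j$ between $w_j$ and $w_{j+1}$, except in two thin layers. By Lemma~\ref{lem:Hj},
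\begin{equation}\label{eq:Hw}
\partial_w\cH_w\leq-\sum_{j\geq2}\chi_j'H_j\leq0,\qquad R_1^{-K_0}(1+w)^{-100KK_0}H_*\leq\cH_w\leq H_*.
\end{equation}

\subsection{The metric}
Let $b(s):=\log(1+e^s)$, so that $b'=1-e^{-b}\geq b/(1+b)$. We define the positive functions
\[
T:=1+b(t),\qquad r:=b(u)^\varepsilon,\qquad w:=b(u)+b(s_1),
\]
\begin{equation}\label{eq:A}
A:=(2-\tanh v_1)\exp(e^{-t})\left(\Big(\frac Tr\Big)^\theta+\frac{r^{1+\theta}}{\theta T}+\frac1{\theta rT}\right).
\end{equation}
Note that $T'=1/(1+e^{-t})$ and $0\leq TT''\leq T'$. The metric of $M$ is given by
\begin{equation}\label{eq:H}
H:=p_t^2+\cA+\cZ+\cB+\cV+T^{-4}\cK,
\end{equation}
where
\begin{align*}
\cA&:=AS,\qquad\qquad \cZ:=(LA)^{2L}z^2,\\
\cB&:=\kappa^2T^{-2}\big(|\xi|^2+p_u^2+|p_v|^2+p_{s_2}^2+z^2e^{-s_2}+z^2\cosh|v|\big),\\
\cV&:=T^{-\kappa}(1+s_2^2)\,e^{\varphi(\tau_2)}|f_2|^2_{\tau_2},\\
\cK&:=\cH_w+p_{s_1}^2+\frac{z^2}{\log(1+b(s_1))}+W,\qquad W:=(1+s_1^2)^m\,e^{\varphi(\tau_1)}|f_1|_{\tau_1}^2.
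\end{align*}
This is a smooth function on $T^*M$, and it is a positive definite quadratic form on each fiber.

The last factor of \eqref{eq:A} is at least $1$, as one sees by comparing $r$ with $T$. Moreover $T/r\leq A^{1/\theta}$, and both $r^\theta$ and $r^{-2}$ are at most $AT/r$. Hence
\begin{equation}\label{eq:Abounds}
A\geq\exp(e^{-t}),\qquad T'\geq\frac1{1+\log A},\qquad \max(T,r,1/r)\leq A^{3/\theta^2}.
\end{equation}

\begin{prop}\label{prop:volume}
The metric \eqref{eq:H} is complete and has finite volume.
\end{prop}

\begin{proof}
The projection of $M$ to $N\times N\times\R^{2n_0+n_1+5}$ is proper, and it is $1$-Lipschitz since $\cH_w\leq H_*$. So $M$ is complete.

By \eqref{eq:Hw}, $H$ is bounded from below by $AS$ plus a positive constant times
\begin{multline*}
T^{-4}(1+w)^{-100KK_0}\Big(p_t^2+p_u^2+|p_v|^2+p_{s_1}^2+p_{s_2}^2+p_\zeta^2+|\eta|^2+|\xi|^2\\
+z^2\big(\cosh|v|+|Z|^{2k}+\zeta^{2k}\big)+W+T^\kappa\cV\Big).
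\end{multline*}
The forms $|\cdot|^2_\tau$ have determinant $1$. The density of the projected volume is thus at most a constant times
\[
\frac{\big(T(1+b(u))\big)^{C_1}}{A^m}\cdot\frac{(1+b(s_1))^{C_1}}{(1+s_1^2)^m}\cdot\frac{e^{-\varphi(\tau_1)-\varphi(\tau_2)}}{1+s_2^2}\cdot\frac{(\cosh|v|)^{-1/4}}{(1+|Z|+|\zeta|)^{k/2}},
\]
where $C_1$ does not depend on $m$. By \eqref{eq:Abounds}, $1+|t|$ and $1+|u|$ are bounded by a constant times a power of $A$ that does not depend on $m$ either. As $k/2>2n_0+1$, the density is integrable for large $m$.
\end{proof}

\section{Geodesics with a vanishing momentum}\label{se:vanishing}

From now on, we work on $\{H=1\}$ and lift $\tau_1,\tau_2$ to $\Hyp$. The momenta $z$, $f_1$ and $f_2$ are conserved. The equations $\dot P=zA\,\partial_QS$ and $\dot Q=-zA\,\partial_PS$ read
\begin{equation}\label{eq:rotation}
\dot P-\tau_2\dot Q=2izA\,(P-\tau_2Q).
\end{equation}
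Thus all the pairs $(P_i,Q_i)$ move by the same element of $\mathfrak{sl}_2(\R)$, which acts on $\Hyp$ as the rotation about $\tau_2$ of angular speed $4|z|A$. In particular $\Delta$ is conserved, and $S$ vanishes either identically or nowhere along a geodesic. Since $\cA,\cZ\leq1$ and $L$ is large, \eqref{eq:S} and \eqref{eq:Abounds} give
\begin{equation}\label{eq:level}
2A\Delta\leq1,\qquad |z|\,T^4A\leq\theta^3.
\end{equation}

Let $\nabla\log S$ be the gradient with respect to $\tau_2$, taken to be zero if $S=0$. We set $\beta:=\cA/\cosh^2d$ if $\Delta>0$ and $\beta:=0$ otherwise, so that
\[
\cA\,|\nabla\log S|^2=\cA-\beta,\qquad 0\leq\beta\leq\min(\cA,2A\Delta).
\]
Let $\lambda_1,\lambda_2,\lambda_3$ be the three terms of the last factor of \eqref{eq:A}, divided by their sum. Then
\begin{equation}\label{eq:a}
a:=T\partial_t\log A=-Te^{-t}+T'(\theta\lambda_1-\lambda_2-\lambda_3)\leq\theta T'.
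\end{equation}
All three cases of the proof rely on the following virial inequality.

\begin{lem}\label{lem:virial}
Let $\cP:=p_t^2+\cB$ and $U:=Tp_t-\kappa^2T'\xi(\nabla\log S)$. Then $|U|\leq2T\sqrt{\cP}$ and
\begin{equation}\label{eq:virial}
\dot U\geq T'\Big(\frac{\cP}2+\frac{\kappa^2}2(1-\beta-\cZ)-\theta^3\Big)-\frac a2(\cA+2L\cZ).
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $|\xi|\leq T\sqrt\cB/\kappa$. Hamilton's equations give
\[
(Tp_t)^{\displaystyle\cdot}=T'\Big(\cP+\frac\kappa2\cV+2T^{-4}\cK\Big)-\frac a2(\cA+2L\cZ).
\]
We have $\dot\tau_2=\kappa^2T^{-2}\xi$, and the covariant derivative of $\xi$ is $-\frac12\partial_{\tau_2}(\cA+\cV)$. The Hessian of $\log S$ has eigenvalues in $[0,1]$, and $|\partial_{\tau_2}\cV|\leq2\cV$. Taking \eqref{eq:rotation} into account, we get
\[
\big(\xi(\nabla\log S)\big)^{\displaystyle\cdot}\leq\cB+\cV-\tfrac12(\cA-\beta)+4|z|A|\xi|.
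\]
By \eqref{eq:level}, $4\kappa^2|z|A|\xi|\leq\theta^3$. The derivative of the factor $T'$ contributes at most $\kappa^2T''|p_t||\xi|\leq\frac\kappa2T'\cP$. We conclude with the identity $1-\beta-\cZ=\cP+\cV+T^{-4}\cK+(\cA-\beta)$.
\end{proof}

\begin{prop}\label{prop:vanishing}
On a closed geodesic, $z$, $f_1$ and $f_2$ are non-zero, and $\tau_1,\tau_2$ are closed curves in $\Hyp$.
\end{prop}

\begin{proof}
If $z=0$ and $S=0$, then $\dot U>0$ by Lemma~\ref{lem:virial}. If $z=0$ and $S\neq0$, then $\dot p_{v_1}=-\frac12S\,\partial_{v_1}A>0$. If $z\neq0$ and $f_i=0$, then $\dot p_{s_i}>0$; for $i=1$, this uses \eqref{eq:Hw}. In each case, a function on $T^*M$ increases strictly, so the geodesic is not closed.

After one period, $(\tau_i,f_i)$ is moved by an element of $\Gamma$. This element fixes $f_i\neq0$, so it is not hyperbolic and must be trivial.
\end{proof}

By reversing time, we may assume that $z>0$. We say that the charge is \emph{small} if $z\leq(\Delta/L)^{2L}$, and \emph{large} otherwise. We change the coordinates on each copy of $\Hyp$ by an element of $\SL_2(\R)$, which also acts on the corresponding momenta, so that $f_1=f_2=(1,0)$. This does not affect the bounds on $\varphi$ and $q$. With the notation \eqref{eq:Xi} on each copy, we then have
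\[
W=(1+s_1^2)^me^{\Phi(\tau_1)},\qquad \cV=T^{-\kappa}(1+s_2^2)e^{\Phi(\tau_2)}.
\]

\section{Geodesics of small charge}\label{se:small}

In this section, we assume that there exists a closed geodesic of small charge. We write $\tau_2=x+iy$, and constants $C$ depend only on $\sigma$.

Let $T_0:=\max(\theta^{-1/2},\Delta^{-20})$. We have $A\cosh d\leq1/(2\Delta)$. By \eqref{eq:Abounds}, the quantities $A$, $T$, $T_0$ and $e^d$ are thus bounded by powers of $1/\Delta\geq2$ that depend only on $\theta$. Since $z\leq(\Delta/L)^{2L}$ and $L$ is large,
\begin{equation}\label{eq:negligible}
L\cZ\leq\theta^3,\qquad z\,\Delta^{-2}\,(T+T_0^2)\leq\theta^3.
\end{equation}
In particular, \eqref{eq:a} and \eqref{eq:virial} give
\begin{equation}\label{eq:virial2}
\dot U\geq T'\Big(\frac\cP2+\frac{\kappa^2}2(1-\beta)-2\theta\Big).
\end{equation}
We will also use the bounds
\begin{equation}\label{eq:speeds}
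|\dot\tau_2|,\ |\dot s_2|\leq\kappa\sqrt\cP/T,\qquad |\dot c_0|=4zA\sinh d\leq2z/\Delta.
\end{equation}

We will see that the geodesic drifts forwards when $d$ is small, at a speed comparable to $z\omega/\Delta$, where
\[
\omega:=e^{\varphi(c_0)}(1+s_2^2)\,T^{-\kappa}\cosh^3d.
\]
The next two lemmas show that $d$ is small most of the time, for the weight $\omega$.

\begin{lem}\label{lem:inner}
We have $\oint_{\{t\leq0\}}\omega\leq C\theta^{1/4}\oint\omega$.
\end{lem}

\begin{proof}
We claim that $\dot U\geq\kappa^2T'/8$ whenever $T\leq T_0$. If $t\leq0$ or $\lambda_1\leq\frac12$, then $a\leq-T'/4$, and the claim follows from \eqref{eq:virial} and $\cA\geq\beta$. Otherwise,
\[
\theta T^{1+\theta}>r^{1+2\theta}+r^{\theta-1}\geq1.
\]
Hence $1/r\leq T^2$ and $T>\theta^{-1/2}$, so that $T_0=\Delta^{-20}$. It follows that $A\leq6e\,T^{3\theta}$ and $\beta\leq2A\Delta\leq12e\,T_0^{3\theta-1/20}\leq\frac12$. The claim now follows from \eqref{eq:virial2}.

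Let $I$ be a component of the set of times $\{T<T_0\}$ that meets $\{t\leq0\}$. On $I$, we have $|U|\leq2T$ and, by the claim and \eqref{eq:Abounds}, $\dot U\geq1/(C\log T_0)$. Taking $U$ as the variable of integration, we get
\[
|I|\leq CT_0\log T_0,\qquad |I\cap\{t\leq0\}|\leq C\log T_0,\qquad \int_IT^{-1}\leq C\log^2T_0.
\]
On the other hand, $|I|\geq T_0-2$ because $|\dot T|\leq1$. By \eqref{eq:negligible} and \eqref{eq:speeds}, the four factors of $\omega$ vary on $I$ by ratios at most $2$, $C\log^4T_0$, $T_0^{1/40}$ and $\Delta^{-3}\leq T_0^{3/20}$ respectively. So $\max_I\omega\leq CT_0^{1/4}\min_I\omega$, and
\[
\int_{I\cap\{t\leq0\}}\omega\leq CT_0^{-1/2}\int_I\omega\leq C\theta^{1/4}\int_I\omega.
\]
It remains to sum over the components.
\end{proof}

\begin{lem}\label{lem:round}
We have $\oint\omega\tanh^2d\leq C\theta^{1/4}\oint\omega$.
\end{lem}

\begin{proof}
By \eqref{eq:speeds}, $|\dot\omega|/\omega\leq5\kappa\sqrt\cP/T+8z/\Delta$. Since $\kappa=1/40$, this gives $|\dot\omega U|\leq\omega(\cP/4+\theta)$. We have $1-\beta\geq\tanh^2d$, and $T'\geq\frac12$ for $t\geq0$. Therefore \eqref{eq:virial2} implies
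\[
(\omega U)^{\displaystyle\cdot}\geq\omega\Big(\frac{\kappa^2}4\tanh^2d-3\theta\Big)\quad\text{if }t\geq0,\qquad (\omega U)^{\displaystyle\cdot}\geq-\omega\quad\text{if }t\leq0.
\]
We integrate over a period and apply Lemma~\ref{lem:inner}.
\end{proof}

\begin{prop}\label{prop:small}
There is no closed geodesic of small charge.
\end{prop}

\begin{proof}
The functions
\[
\mu_1:=\xi_x+\frac{|Q|^2}{4z},\qquad \mu_2:=x\xi_x+y\xi_y+\frac{P\cdot Q}{4z}
\]
generate the translations and the dilations of $\Hyp$, acting simultaneously on $(\tau_2,\xi)$ and on $(P,Q)$. They Poisson commute with $|\xi|^2$ and $S$, hence with $H-\cV$. So $\dot\mu_1=-\frac12\partial_x\cV$ and $\dot\mu_2=-\frac12(x\partial_x+y\partial_y)\cV$.

By \eqref{eq:S}, we have $4zy\mu_1=\Delta y/y_0+4zy\xi_x$ and $4z(\mu_2-x\mu_1)=\Delta(x_0-x)/y_0+4zy\xi_y$. By \eqref{eq:hyp} and \eqref{eq:negligible}, $\mu_1$ is positive, and $X:=\mu_2/\mu_1$ satisfies
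\[
\tfrac12e^{-d}\leq\frac{4zy\mu_1}\Delta\leq2e^d,\qquad \frac{|X-x|}y\leq2\sinh d+\theta.
\]
Its derivative is
\[
\dot X=\frac{\cV}{2\mu_1}\Big(1-(x-X)\varphi_x-y\varphi_y\Big),
\]
and the last factor differs from $1$ by at most $\sigma\sqrt{1+(X-x)^2/y^2}$. Since $\sigma<1$ and $|\varphi(\tau_2)-\varphi(c_0)|\leq d$, there exists $d_0>0$, depending only on $\sigma$, such that
\[
\frac\Delta z\dot X\geq\frac\omega C\quad\text{if }d\leq d_0,\qquad \frac\Delta z\dot X\geq-C\omega\quad\text{for all }d.
\]
For small $\theta$, Lemma~\ref{lem:round} then gives $\oint\dot X>0$. But the deck transformation of the geodesic is trivial by Proposition~\ref{prop:vanishing}, so $X$ is periodic. This is a contradiction.
\end{proof}

\section{Geodesics of large charge}\label{se:large}

We now assume that there exists a closed geodesic of large charge. We write $\tau_1=x+iy$ and $E:=1/z\geq1$, so that $\Delta<LE^{-1/(2L)}$. Let $j_0\geq1$ be the smallest integer such that $E\leq R_{j_0-1}$. The fields of index $j\geq j_0$ are strong for our geodesic. We show that it moves little while it crosses the other fields, and that each crossing is followed by a much larger drift.

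\subsection{Crossing the weak fields}

\begin{lem}\label{lem:weak}
Assume that $j_0\geq2$. Every time interval on which $w\leq R_{j_0}$ is bounded, and the length of $\tau_1$ on it is at most $\log E$.
\end{lem}

\begin{proof}
We have $E>R_{j_0-2}\geq R_0$. On the interval, the choice of $\varepsilon$ thus gives $r\leq w^\varepsilon\leq E^{1/(8L)}$. Let
\[
U_1:=U+\frac{1+\theta}\varepsilon\,\frac{b(u)}{b'(u)}\,p_u.
\]
The function $b/b'$ is increasing and $\partial_w\cH_w\leq0$. So $U_1$ satisfies \eqref{eq:virial} with $a$ replaced by
\begin{align*}
a_1&:=a+(1+\theta)\,r\partial_r\log A\\
&\phantom{:}=-Te^{-t}+\lambda_1\theta(T'-1-\theta)+\lambda_2\big((1+\theta)^2-T'\big)-\lambda_3(1+\theta+T')\\
&\phantom{:}\leq(1-T'-e^{-t})+4\theta\lambda_2-\theta^2.
\end{align*}
The term $1-T'-e^{-t}$ is negative, and it is at most $-\frac12$ for $t\leq0$.

We claim that $\dot U_1\geq\theta^3T'$. If $t\leq0$ or $\lambda_2\leq\theta/8$, then $a_1\leq-\theta^2/2$, whence $\dot U_1\geq T'(\theta^2/4-\theta^3)$. Otherwise, $A\leq24e\,\theta^{-2}r^{1+\theta}\leq CE^{1/(4L)}$. As $E>R_0$, we get $\beta\leq2A\Delta\leq\theta$ and $L\cZ\leq\theta$. Since $a_1\leq8\theta T'$, this gives $\dot U_1\geq T'(\frac{\kappa^2}2(1-2\theta)-9\theta)$. The claim follows in both cases.

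Hence $\dot U_1\geq\theta^3/(1+\log E)$ by \eqref{eq:Abounds} and \eqref{eq:level}, and the interval is bounded because $U_1$ is periodic. On a unit covector of the first copy of $N$, the form $H_j$ takes the value $R_j^{-6}$, and $H_j$ occurs in $\cH_w$ only if $1+w\leq2R_j$. Since $|U_1|\leq CT(1+w)$, we get
\[
|\dot\tau_1|\leq\frac4{R_1T^2(1+w)^2}\leq\frac C{R_1(1+|U_1|)^2}.
\]
The length of $\tau_1$ is thus at most $CR_1^{-1}(1+\log E)\leq\log E$.
\end{proof}

\subsection{The mean force}
In the rest of the article, we replace arclength by the time $\int T^{-4}$, to which dots and integrals now refer. The variables $(\tau_1,Z,\zeta,s_1)$ and their momenta then follow the Hamiltonian $\frac12\cK$, which depends on time through $u$. By \eqref{eq:level},
\begin{equation}\label{eq:K}
\cK\leq T^4\leq E,\qquad |\dot w|\leq2E.
\end{equation}
By Lemma~\ref{lem:Hj}, if $j\geq1$ and $E\leq R_j$, then
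\begin{equation}\label{eq:port}
G_j\leq3E\ \Rightarrow\ |\eta|,|Z|\leq\rho_{j+1}^{1/2},\qquad H_j\leq3E\ \Rightarrow\ |\zeta|,|p_\zeta|\leq\rho_{j+1}^{1/2}.
\end{equation}

The first lemma says that the transition layers have a negligible effect. The second one says that the potential $W$, which drives the drift, is not too small on average.

\begin{lem}\label{lem:interface}
Let $\psi_j:=\min(\chi_j(w),1-\chi_j(w))$. The numbers $\delta_j$ can be chosen, independently of the geodesic, so that for all $j\geq\max(j_0,2)$ and all bounded intervals $J$,
\[
\int_J\psi_j\,|\ud H_{j-1}|\leq R_{j+1}^{-1}(|J|+1).
\]
\end{lem}

\begin{proof}
We denote by $C_j$ constants that depend neither on the geodesic nor on the numbers $\delta_i$. Where $\psi_j\neq0$, we have $H_j\leq\cH_w\leq E$, so that $|\ud H_{j-1}|\leq C_j$ by \eqref{eq:port}. By \eqref{eq:Hw} and \eqref{eq:K},
\[
2\dot p_{s_1}\geq b'(s_1)\chi_j'(w)H_j-mE,\qquad |p_{s_1}|\leq\sqrt E.
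\]
Here $E\leq R_j$ and $H_j\geq z^2/R_j$. The bound $z^2/\log(1+b(s_1))\leq E$ gives $b'(s_1)\geq E^{-3}/2$. Hence $\int_J\chi_j'(w)\leq C_j(|J|+1)$. Since $\psi_j\leq2\delta_j\chi_j'(w)$, it suffices to take $\delta_j$ small.
\end{proof}

\begin{lem}\label{lem:force}
For every compact interval $J$,
\[
\frac{z^2|J|}{\big(1+\log(1+\max_Jw)\big)^2}\leq3m\int_JW+4\sqrt E\,\max_{\partial J}w.
\]
\end{lem}

\begin{proof}
Write $b=b(s_1)\leq w$. We have $\partial_w\cH_w\leq0$ and $b\,\partial_{s_1}W\leq3mW$, so that
\[
2(bp_{s_1})^{\displaystyle\cdot}\geq\frac{z^2bb'}{(1+b)\log^2(1+b)}-3mW\geq\frac{z^2}{(1+\log(1+b))^2}-3mW.
\]
We integrate over $J$.
\end{proof}

\subsection{Excursions}
For $j\geq j_0$, a \emph{$j$-excursion} is a component of the set of times $\{w>w_j\}\subset\R$. It is \emph{short} if its length is at most $\rho_j^4$, and \emph{long} otherwise.

\begin{lem}\label{lem:excursion}
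Let $J$ be a bounded $j$-excursion, so that $j\geq2$.
\begin{enumerate}
\item If $J$ is short, then $w\leq\rho_j^6$ and $G_{j-1}\leq3E$ on $J$.
\item If $J$ is long, then $|J|\geq R_j^8$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\rho=\rho_j$, and recall that $E\leq R_{j-1}=\rho^{1/K}$. At the endpoints of $J$, we have $H_{j-1}\leq2\cH_w\leq2E$, so that $|\eta|$, $|Z|$, $|\zeta|$ and $|p_\zeta|$ are at most $\rho^{1/2}$ by \eqref{eq:port}. On $J$, the coefficient of $H_{j-1}$ in $\cH_w$ is $\psi_j$. During the first $\rho^4$ units of time, \eqref{eq:K} gives $w\leq\rho^6<w_{j+1}-1$, so that $\cH_w=\psi_jH_{j-1}+(1-\psi_j)H_j$.

(1) The potential $W$ exerts the force $-\frac12W\ud\Phi$ on $\eta$, and $\int_JW\leq\rho^5$. As long as $|\eta|,|Z|\leq\rho^6$, Lemmas~\ref{lem:Hj} and~\ref{lem:interface} show that the other terms of the equations for $(\tau_1,Z,\eta)$ have an integral at most $\rho^{-82}$. These bounds on $\eta$ and $Z$ therefore hold on all of $J$, and the curve $(\tau_1,Z)$ has length at most $\rho^{-82}$. The Hessian of $\Phi$ is bounded. So, after parallel transport to the initial point, marked with the index $0$,
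\[
\eta=\eta_0-\frac12\Big(\int W\Big)\ud\Phi_0+O(\rho^{-77}).
\]
As $W\geq0$, the orbit stays within $O(\rho^{-77})$ of a straight segment in a fiber, and its endpoints are that close to those of the segment. The function $G_{j-1}$ is convex on this segment. Near the segment $|\ud G_{j-1}|\leq C\rho^{12}$, by \eqref{eq:norm} and because $|Y_{j-1}|^{2k}\leq2E^3R_{j-1}\leq\rho$ at the initial point. Hence $G_{j-1}\leq2E+1$ on $J$.

(2) Assume that $\rho^4<|J|<R_j^8$. By Lemma~\ref{lem:interface}, the term $H_{j-1}$ changes $\zeta$ and $p_\zeta$ by at most $1$ on $J$. Since $\cH_w\leq E$, the terms $H_i$ with $i\geq j$ contribute at most $R_j^{-10}\sqrt E$ to $|\dot\zeta|$. So $|\zeta|\leq\rho/2$ on $J$. Each of these terms thus contributes to $\dot p_\zeta$ the non-negative force $kz^2\rho_i^{-2}(1-\zeta/\rho_i)^{2k-1}$, multiplied by its coefficient in $\cH_w$. The coefficient of $H_j$ is at least $\frac12$ during the first $\rho^4$ units of time. Therefore $p_\zeta$ increases over $J$ by at least $2^{-2k}z^2\rho^2-1\geq\rho$, which contradicts the bounds at the endpoints.
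\end{proof}

The \emph{level} of an instant is the largest $j\geq j_0$ such that this instant belongs to a long $j$-excursion, and it is $j_0-1$ if there is no such $j$. Since $w>w_1=0$, the level is at least $1$. There are finitely many long excursions per period, and the closure of a long $(j+1)$-excursion lies in a long $j$-excursion. The level is thus a periodic step function whose jumps are $\pm1$. We call \emph{phase} the closure of a maximal interval on which it is constant.

Every $(j+1)$-excursion that meets a phase of level $j$ is short. By Lemma~\ref{lem:excursion}, we have $w\leq\rho_{j+1}^6$ on such a phase. In particular, Lemma~\ref{lem:weak} applies to the phases of level $j_0-1$.

\subsection{The drift in the strong fields}

\begin{lem}\label{lem:center}
On a phase of level $j\geq j_0$, there exists a curve $c$ in $\Hyp$ with $\dist(c,\tau_1)\leq1$ that satisfies \eqref{eq:pseudo} with $\dot l:=W/(2zR_j^4)$ and $\delta:=R_j^{-1/2}$.
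\end{lem}

\begin{proof}
Write $R=R_j$, $B:=zR^4$ and $\rho=\rho_{j+1}$. On the phase, we have $w_j\leq w\leq\rho^6$. So $\cH_w$ is a convex combination of $H_{j-1}$, $H_j$ and $H_{j+1}$, the first of which has coefficient $\psi_j$ (it is absent if $j=1$). Moreover $G_j\leq3E$. This follows from $H_j\leq2\cH_w$ where $w\leq w_{j+1}$, and from Lemma~\ref{lem:excursion} elsewhere.

By \eqref{eq:field}, we can write $\vartheta_j=R^4(\ud x/y-Y_j^+\cdot\ud Y_j^-)+\ud F$ on $\Hyp\times\R^{2n_0}$. The components $(p_x,p_y,p_Y)$ of $\eta-z\,\ud F$ in the coordinates $(x,y,Y_j)$ are canonical momenta, and
\[
G_j=R^{-6}\big((yp_x-B)^2+(yp_y)^2\big)+\big(\text{a function of }Y_j\text{ and }p_Y\big).
\]
In particular, $|yp_x-B|$ and $|yp_y|$ are at most $\epsilon_0B$, where $\epsilon_0:=2E^{3/2}/R\leq R^{-3/4}$. The functions $\mu_1:=p_x$ and $\mu_2:=xp_x+yp_y$ Poisson commute with $H_j$. So does the guiding center
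\[
c=x_c+iy_c:=\frac{\mu_2+iB}{\mu_1}=x+\frac{yp_y+iB}{p_x},
\]
which is at distance $O(\epsilon_0)$ from $\tau_1$. The contribution of $W$ to $(\dot x_c,\dot y_c)$ is
\[
\frac W{2B}\Big(-y_c\big(y\Phi_y+(x-x_c)\Phi_x\big),\ y_c^2\Phi_x\Big),
\]
where the derivatives are taken at $\tau_1$. Since the Hessian of $\Phi$ is bounded, it differs from $\dot l\,\Xi(c)$ by at most $C\epsilon_0\dot l$ in the hyperbolic norm.

It remains to bound the contributions of $H_{j-1}$ and $H_{j+1}$. By \eqref{eq:port}, we have $|\eta|,|Z|\leq\rho$. The covector $(p_x-B/y)\ud x+p_y\ud y$ is equal to $\lambda_\tau-R^2\lambda_Z\cdot\ud q$ for $\lambda=\eta-z\vartheta_j$. As $B\geq R^3$, it follows that $|\ud c|\leq C\rho$. Since $\{c,H_{j+1}\}=\{c,G_{j+1}\}$, Lemmas~\ref{lem:Hj} and~\ref{lem:interface} show that these contributions have a total size at most $\rho^{-80}(|J|+1)$ on a subinterval $J$. By Lemma~\ref{lem:force},
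\[
|J|\leq\rho^7\Big(\int_JW+1\Big)\leq\rho^8(l(J)+1).
\]
The left-hand side of \eqref{eq:pseudo} is thus at most $(C\epsilon_0+\rho^{-70})(l(J)+1)\leq\delta(l(J)+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:volume}, \ref{prop:vanishing} and~\ref{prop:small}, we only have to exclude the closed geodesic of this section. Its coordinate $x$ is periodic by Proposition~\ref{prop:vanishing}.

Suppose first that the level is constant. It is at least $j_0$ by Lemma~\ref{lem:weak}. Since $W>0$, Lemmas~\ref{lem:center} and~\ref{lem:drift}(2), applied to a large number of periods, contradict the periodicity of $x$. All phases are therefore bounded.

We say that a phase $I$ of level $j\geq j_0$ is \emph{drifting} if $l(I)\geq R_j^{1/2}$. By Lemmas~\ref{lem:center} and~\ref{lem:drift}(2), and by \eqref{eq:hyp}, the endpoints of $\tau_1$ on such a phase satisfy
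\begin{equation}\label{eq:gain}
x_+-x_-\geq R_j^{\gamma/3}(y_-+y_+).
\end{equation}
On any other phase of level $j$, they are at distance at most $(C_0+1)\log R_j$. This follows from Lemma~\ref{lem:drift}(1) if $j\geq j_0$, and from Lemma~\ref{lem:weak} if $j=j_0-1$.

A phase $I$ on which the level has a local maximum $j$ is the closure of a long $j$-excursion. So $|I|\geq R_j^8$ by Lemma~\ref{lem:excursion}, while $w=R_{j-1}$ on $\partial I$ and $w\leq R_j^{6K}$ on $I$. Lemma~\ref{lem:force} gives $\int_IW\geq R_j^7$, so that $I$ is drifting. In particular, drifting phases exist.

Consider two consecutive drifting phases, and let $j$ be the larger of their levels. Between them, the level has no local maximum. The intermediate phases thus have levels less than $j$, and each level occurs at most twice. Hence $\tau_1$ moves across this gap by a distance at most
\[
2(C_0+1)\sum_{i<j}\log R_i\leq4(C_0+1)\log R_{j-1}\leq\frac\gamma3\log R_j.
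\]
The last inequality holds for large $K$, because $R_j=R_{j-1}^{100K}$ and $C_0,\gamma$ depend only on $\sigma$. By \eqref{eq:hyp}, $x$ decreases across the gap by less than $R_j^{\gamma/3}y$, where $y$ is the height of $\tau_1$ at the end of the gap adjacent to the drifting phase of level $j$. This is one of the two terms gained in \eqref{eq:gain} by that phase, and distinct gaps correspond to distinct terms. Summing over a period, we get $\oint\dot x>0$, a contradiction.
\end{proof}

\end{document}
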